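# Wave trains under unbounded phase modulations: global stability, Whitham's equation beyond shocks, and mixing of wave numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spectrally stable wave train of a reaction–diffusion system, in any space dimension, is modulationally stable for all time under every phase modulation with small gradient. The phase may be unbounded, and nothing is assumed to be localized. The phase stays within $O(\sqrt t)$ of the viscosity solution of Whitham's equation, also after shocks form, and this rate is optimal. In one dimension we determine the long-time behaviour of solutions with different wave numbers at $\pm\infty$. We obtain weak shocks, rarefaction waves and diffusive mixing, the last two without smallness of the wave-number offset. The main tool is a maximum principle for the wave vector, proved by estimating the Fisher information of an adjoint density.

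## 1. Introduction

### 1.1 Setting

Consider
$$u_t=D\Delta u+f(u),\qquad x\in\mathbb R^n,\quad u\in\mathbb R^d,\tag{1.1}$$
with $D$ symmetric positive definite and $f$ smooth. A *wave train* is a solution $U(k\cdot x-\omega t)$, where $k\ne0$ and $U$ has minimal period $2\pi$. Its Bloch operators on $L^2(\mathbb T)$, $\mathbb T=\mathbb R/2\pi\mathbb Z$, are
$$\mathcal L(\xi)=D(k\partial_\theta+i\xi)^2+\omega\partial_\theta+f'(U),\qquad \xi\in\Omega_k=\{|\xi\cdot k|\le |k|^2/2\}.$$
We call the wave train *stable* if:

- $0$ is an algebraically simple eigenvalue of $\mathcal L(0)$, and all other spectrum of the operators $\mathcal L(\xi)$, $\xi\in\Omega_k$, has negative real part;
- the eigenvalue $\lambda(\xi)$ that continues $0$ satisfies $\operatorname{Re}\lambda(\xi)\le-c|\xi|^2$ for small $\xi$, with $c>0$.

For $n=1$ this is the hypothesis of Sandstede, Scheel, Schneider and Uecker [SSSU]. Every stable wave train belongs to a smooth family of stable wave trains. We fix such a family $U(\theta;k)$, $\omega(k)$ over an open convex set $\mathcal O\subset\mathbb R^n\setminus\{0\}$, and a compact convex set $\mathcal K\subset\mathcal O$. Neither set needs to be small. Then
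$$\lambda(\xi)=-i\,b(k)\cdot\xi-A(k)\xi\cdot\xi+O(|\xi|^3),$$
where $b=\nabla\omega$ is the group velocity and $A$ is symmetric positive definite.

Since the work of Howard and Kopell [HK], one expects a solution close to $U(\phi;\nabla\phi)$ to keep this form, with a phase governed on large scales by Whitham's equation
$$\Phi_t+\omega(\nabla\Phi)=0.\tag{1.2}$$

### 1.2 Previous results

Stability under localized perturbations goes back to Schneider [S]. For $n=1$, small phase offsets were treated in [SSSU, JNRZ] and large ones by Iyer and Sandstede [IS]. De Rijk [dR] removed all localization assumptions. The strongest general result I know is by Alexopoulos and de Rijk [AdR]. It covers $n=1$ and any *bounded* phase modulation with sufficiently small derivative. In all these results the wave number relaxes to a single constant.

Different wave numbers at $\pm\infty$ force the modulation to grow linearly. This case is stated as open in [SSSU, §1], [dR, §6.3] and [AdR, Remark 1.1]. Two kinds of partial result exist.

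- For the real Ginzburg–Landau equation, whose symmetries simplify the problem, diffusive mixing of wave numbers was proved by Bricmont and Kupiainen [BK] and by Gallay and Mielke [GM].
- For general systems with $n=1$, Doelman, Sandstede, Scheel and Schneider [DSSS] justified modulation equations on long finite time intervals, and (1.2) only before shocks form. They also constructed weak viscous shocks and proved their stability under exponentially localized perturbations.

For $n\ge2$, even bounded nonlocalized perturbations of wave trains had not been treated; see [dRvW].

### 1.3 New results

We take $u_0\in L^\infty$ and Lipschitz functions $\phi_0:\mathbb R^n\to\mathbb R$ and $g:\mathbb R^n\to\mathcal K$ with
$$\|u_0-U(\phi_0;g)\|_\infty+\|\nabla\phi_0-g\|_\infty+\|\nabla g\|_\infty\le\varepsilon.\tag{D}$$
Let $u$ solve (1.1) with data $u_0$, and let $\Phi$ be the viscosity solution of (1.2) with data $\phi_0$. Each theorem includes the assertion that $u$ is global and has a smooth real-valued phase $\phi(x,t)$ for $t\ge1$. The phase is defined in Section 2. Norms are taken in $x$.

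**Theorem 1 (global stability and Whitham's equation).** *Let $n\ge1$. There are $\varepsilon_0,C>0$ such that, if (D) holds with a constant $g\equiv k_0\in\mathcal K$ and $\varepsilon\le\varepsilon_0$, then for all $t\ge1$*
$$\|u-U(\phi;\nabla\phi)\|_\infty+\|\nabla\phi-k_0\|_\infty\le C\varepsilon,\tag{1.3}$$
$$\|\phi-\Phi\|_\infty\le C\varepsilon\sqrt t.\tag{1.4}$$

No convexity or nondegeneracy of $\omega$ is assumed. For data $\phi_0(x)=\Phi_0(\delta x)/\delta$, the rescaled phase $\delta\phi(X/\delta,T/\delta)$ converges to the viscosity solution with data $\Phi_0$. The error is $O(\sqrt{\delta T})$ for all $T\ge\delta$, and $\varepsilon$ stays fixed as $\delta\to0$.

The next two theorems allow the wave number to range over all of $\mathcal K$.

**Theorem 2 (rarefaction waves and shocks).** *Let $n=1$ and suppose $\omega''$ does not vanish on $\mathcal O$. For each $\eta>0$ there are $\varepsilon,C>0$ such that, if (D) holds and $\omega'(g(x))$ is nondecreasing, then for all $t\ge1$*
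$$\|u-U(\phi;\phi_x)\|_\infty+\|\phi_x-\Phi_x\|_\infty\le\eta,\qquad \|\phi-\Phi\|_\infty\le C\sqrt t.$$
*Suppose also that $\phi_0'\to k_\pm$ as $x\to\pm\infty$. Let $k^{\rm R}(x/t)$ be the entropy solution of $k_t+\omega(k)_x=0$ with step data $k_\pm$. Then*
$$|u-U(\phi;\phi_x)|+|\phi_x-k^{\rm R}(x/t)|\to0\qquad(t\to\infty).$$
*The convergence is uniform in $x$ if $\omega'(k_-)\le\omega'(k_+)$. Otherwise $k^{\rm R}$ is a weak shock with Rankine–Hugoniot speed $c_s$, and the convergence is uniform on $|x-c_st|\ge\gamma t$ for each $\gamma>0$.*

**Theorem 3 (diffusive mixing of wave numbers).** *Let $n=1$ and let $\omega$ be affine with slope $c_g$. Let $\Psi$ solve the phase diffusion equation*
$$\Psi_t+\omega(\Psi_x)=A(\Psi_x)\Psi_{xx},\qquad\Psi(0)=\phi_0.$$
*For each $\eta>0$ there are $\varepsilon,C>0$ such that (D) implies, for all $t\ge2$,*
$$\|u-U(\phi;\phi_x)\|_\infty+\|\phi_x-\Psi_x\|_\infty\le\min\{\eta,\,Ct^{-1/8}\log t\},\qquad\|\phi-\Psi\|_\infty\le C\log t.$$
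*If $\phi_0'\to k_\pm$ as $x\to\pm\infty$, then $\phi_x-k^{\rm mix}((x-c_gt)/\sqrt t)\to0$ uniformly. Here $k^{\rm mix}(x/\sqrt t)$ solves $k_t=(A(k)k_x)_x$ with step data $k_\pm$.*

Theorem 3 covers stable even Turing patterns, for which $\omega\equiv0$. With step data it also shows that the rate $\sqrt t$ in (1.4) is optimal.

In [SSSU], diffusive mixing is expected when $\omega''(k_0)=0$. Theorem 1 shows that this condition alone is not enough. If $\omega'''(k_0)\ne0$ and $k_\pm=k_0\pm\varepsilon$, the entropy solution contains a fan, so the transition region has width of order $t$.

We do not treat strong shocks or the inner profile of a shock.

### 1.4 Method

Sections 2–4 reduce (1.1) to a scalar viscous Hamilton–Jacobi equation. Its errors are either divergences or quadratic, and they are controlled in weighted mean square by the Hessian of the phase. The reduction uses a large-scale regularity estimate in the spirit of Avellaneda and Lin [AL].

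The errors need not decay in time, and they destroy the pointwise maximum principle. In Section 5 we recover one by testing against an adjoint density $G$, following Evans [E]. The dangerous error then involves $\nabla^2G$. We control it by the dissipation of the Fisher information of $G$, a type of estimate familiar from chemotaxis [W]. The forcing in that estimate is bounded by the dissipation of the phase equation itself, so the argument closes uniformly in time.

## 2. The phase

Fix a compact convex set $\mathcal K'\subset\mathcal O$ containing $\mathcal K$ in its interior, and $a_0>0$ with $A\ge a_0$ near $\mathcal K'$. A *plane wave* is a solution $W(y,s)=U(\theta_0+p\cdot y-\omega(p)s;p)$ with $p\in\mathcal K'$.

We cut off $f$ outside a large ball, so that all solutions are global. Our estimates show that the solutions considered never reach the modified region. Repeated indices are summed, and integrals without limits are over $\mathbb R^n$.

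Let $\langle y\rangle=(1+|y|^2)^{1/2}$, and let $E_R(y)=c_nR^{-n}e^{-\langle y/R\rangle}$ have integral one. Then $|\nabla^jE_R|\le C_jR^{-j}E_R$. This log-concave density satisfies the Poincaré inequality [B]
$$\int E_R\Big|h-\int E_Rh\Big|^2\le CR^2\int E_R|\nabla h|^2.\tag{2.1}$$

**Finite-time estimates.** Let $\mathcal G_t$ be the scalar heat kernel with diffusivity $\|D\|$. The kernel of $e^{tD\Delta}$ is bounded by $C\mathcal G_t$. By Duhamel's formula, any two solutions satisfy
$$|u-\tilde u|(t)\le Ce^{C(t-s)}\,\mathcal G_{t-s}*|u-\tilde u|(s).\tag{2.2}$$
Let $v$ solve the linearization about a plane wave $W$, with $v(s)=(u-W)(s)$. Then $u-W-v$ solves the linearized equation with zero data and a source $O(|u-W|^2)$. By Jensen's inequality it is bounded by $C_T\,\mathcal G_{t-s}*|v(s)|^2$ for $t-s\le T$.

If $T\ge1$ and $|u|\le C$ on $[s,s+T]$, interior parabolic estimates therefore give, at time $s+T$,
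$$\|u-W\|^2_{C^l(B_R(x))}+\|u-W-v\|_{C^l(B_R(x))}\le C_{l,R,T}\int e^{-|y-x|}|v(y,s)|^2dy.\tag{2.3}$$

**Definition of the phase.** For a large ball $B$ centred at $0$ and $k$ near $\mathcal K'$, the map
$$(\theta,k)\mapsto U(\theta+k\cdot y;k)\in L^2(B)$$
is an injective immersion. To see this, note that there is an open set of directions $e$ with $k\cdot e\ge c>0$ for all these $k$.

Two periodic functions that agree on an interval longer than the sum of their periods coincide. So the image determines each $k\cdot e$, hence $k$, hence $\theta\in\mathbb T$. If a tangent vector $(\dot\theta+\dot k\cdot y)U_\theta+\dot k_jU_{k_j}$ vanishes, comparing points one period apart gives $\dot k\cdot e=0$. Thus $\dot k=0$ and $\dot\theta=0$.

Nearest-point projection onto the image is therefore smooth on a tubular neighbourhood. Let $\Theta$ be its $\theta$-component, and define
$$\phi(x,t)=\Theta\big(u(x+\cdot,t)\big),\qquad w=u-U(\phi;\nabla\phi),\qquad r=\phi_t+\omega(\nabla\phi),$$
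with $\phi$ lifted continuously to $\mathbb R$. Let $\mathbf Z$ be the vector of all space-time derivatives of $(\nabla^2\phi,w,r)$ of orders zero to four, and put $Z=|\mathbf Z|$.

After time derivatives are eliminated by (1.1), $\nabla\phi(x,t)$ and $\mathbf Z(x,t)$ are *local functionals*. By this we mean smooth functions of $u(x+\cdot,t)\in C^l(B_R)$, for some $l,R$, with bounded derivatives near the plane waves. On a plane wave, $\phi$ is the exact phase and $\mathbf Z=0$.

Under (D), compare $u$ with the plane wave having phase $\phi_0(x)$ and wave vector $g(x)$ at $(x,0)$. The initial difference is $O(\varepsilon\langle y-x\rangle^2)$. For each $T$ and $\varepsilon\le\varepsilon(T)$, estimates (2.2) and (2.3) give, with a suitable lift,
$$|\phi-\phi_0+\omega(g)t|+|\nabla\phi-g|+Z\le C_T\,\varepsilon\qquad(1\le t\le T).\tag{2.4}$$

While $Z$ is small and $\nabla\phi\in\mathcal K'$, the solution stays well inside the domain of $\Theta$. The phase then extends to later times, and $\nabla\phi$ and $\mathbf Z$ are continuous in time in the supremum norm. This justifies the continuity arguments below.

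**The critical mode.** Write $[\cdot]$ for the mean over $\mathbb T$. Let $U^*(\theta;k)$ span the kernel of $\mathcal L(0)^*$, with $[U^*\cdot U_\theta]=1$. Differentiating the profile equation gives
$$\mathcal L(0)U_{k_j}=-2k_jDU_{\theta\theta}-b_jU_\theta.\tag{2.5}$$
So the eigenfunction for $\lambda(\xi)$ can be chosen analytic in $\xi$, with
$$V(\cdot;\xi)=U_\theta+i\xi_jU_{k_j}+O(|\xi|^2).\tag{2.6}$$
The solvability condition at second order shows that $A$ is the symmetric part of
$$\big[U^*\cdot(\delta_{ij}DU_\theta+2k_iDU_{\theta k_j}+b_iU_{k_j})\big].\tag{2.7}$$

## 3. The phase equation

In Sections 3 and 4 we assume, on a time interval starting at $1$, that
$$\nabla\phi\in\mathcal K',\qquad Z+|b(\nabla\phi)-b_0|\le C\mu,\tag{B}$$
for a constant vector $b_0$ and a small number $\mu$.

**Lemma 3.1.** *There are local functionals $F_0,F_1,Q_1$ such that*
$$\phi_t+\omega(\nabla\phi)=A(\nabla\phi):\nabla^2\phi+\partial_tF_0+\nabla\cdot F_1+Q_1,$$
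*with $|\nabla^jF_0|+|\nabla^jF_1|\le CZ$ for $j\le2$, and $|Q_1|+|\nabla Q_1|\le CZ^2$.*

*Proof.* Put $k=\nabla\phi$ and $\phi_{ij}=\partial_i\partial_j\phi$. Let $P$ stand for a component of $(\nabla^2\phi,w,r)$ or of one of its derivatives. We write $\equiv$ for equality modulo sums of two kinds of term:

- space or time derivatives of expressions $c(\phi,k)P$, with $c$ smooth and periodic in $\phi$;
- products of two such quantities $P$ with a smooth coefficient.

Since $\phi_t=r-\omega$ and $\partial_tk_j=\partial_jr-b_i\phi_{ij}$, the product rule gives
$$c\,\partial_jP\equiv-k_jc_\theta P,\qquad c\,\partial_tP\equiv\omega c_\theta P.\tag{3.1}$$
Insert $u=U(\phi;k)+w$ into (1.1). Up to quadratic terms,
$$0=\{w_t-D\Delta w-f'(U)w\}+U_\theta r+U_{k_j}(\partial_jr-b_i\phi_{ij})-D\big(U_\theta\Delta\phi+2k_iU_{\theta k_j}\phi_{ij}+U_{k_j}\partial_i\phi_{ij}\big).$$
Take the scalar product with $U^*(\phi;k)$ and use (3.1). The braces contribute $-\mathcal L(0)^*U^*\cdot w=0$. With $X=k_jU_{k_j}$, we obtain $mr\equiv m_{ij}\phi_{ij}$, where
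$$m=U^*\cdot U_\theta-(U^*\cdot X)_\theta,$$
$$m_{ij}=U^*\cdot(\delta_{ij}DU_\theta+2k_iDU_{\theta k_j}+b_iU_{k_j})-k_i(U^*\cdot DU_{k_j})_\theta.$$
By (2.7), the means of the coefficients give the terms $r$ and $A:\nabla^2\phi$. It remains to show that the mean-zero parts $\tilde m$ and $\tilde m_{ij}$ cancel.

For $c$ of mean zero, (3.1) gives $cP\equiv|k|^{-2}(\partial_\theta^{-2}c)\Delta P$, where antiderivatives have mean zero. Also $\Delta r=(\partial_t+b\cdot\nabla)\Delta\phi$ up to quadratic terms. With $\varpi=\omega-b\cdot k$, a further use of (3.1) yields
$$\tilde m\,r\equiv|k|^{-2}\varpi\,(\partial_\theta^{-1}\tilde m)\,\Delta\phi,\qquad \tilde m_{ij}\phi_{ij}\equiv|k|^{-2}\tilde m_{ij}k_ik_j\,\Delta\phi.$$
So it suffices to prove $\partial_\theta(m_{ij}k_ik_j)=\varpi\tilde m$. Set
$$J(v)=|k|^2(U^*\cdot Dv_\theta-U^*_\theta\cdot Dv)+\omega\,U^*\cdot v.$$
Then $\partial_\theta J(v)=U^*\cdot\mathcal L(0)v$, so $J(U_\theta)$ is independent of $\theta$. Moreover
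$$m_{ij}k_ik_j=J(X)-\varpi\,U^*\cdot X+|k|^2U^*\cdot DU_\theta.$$
Differentiating and using (2.5) gives $\partial_\theta(m_{ij}k_ik_j)=\varpi m-J(U_\theta)$. Taking means shows $J(U_\theta)=\varpi$, which proves the identity.

The resulting $F_0,F_1,Q_1$ contain at most first derivatives of $(\nabla^2\phi,w,r)$. This gives the bounds. ∎

Let $\chi=L^{-n}\chi_1(\cdot/L)$, where $\chi_1$ is a nonnegative mollifier supported in the unit ball and $L\ge1$. Define
$$\psi=\chi*(\phi-F_0),\qquad Y(x,t)^2=\frac1{|B_L|}\int_{B_L(x)}Z(y,t)^2dy.$$
We write $C_L$ for constants that depend on $L$. The number $\mu$ is always small depending on $L$.

**Lemma 3.2.** *We have*
$$\psi_t+\omega(\nabla\psi)=A(\nabla\psi):\nabla^2\psi+\nabla\cdot F+Q,\tag{3.2}$$
$$|\nabla^2\psi|+|F|\le CY,\qquad|\nabla^3\psi|+|\nabla F|\le \frac CLY,\qquad|Q|+|\nabla Q|\le C_LY^2.\tag{3.3}$$

*Proof.* Convolve the equation of Lemma 3.1 with $\chi$. By Poincaré's inequality, the mean square of $\nabla\phi-\nabla\psi(x)$ over $B_L(x)$ is at most $C_LY^2$. Taylor expansion about $\nabla\psi(x)$ gives
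$$\chi*\omega(\nabla\phi)=\omega(\nabla\psi)+b(\nabla\psi)\cdot\nabla\chi*F_0+O(C_LY^2),$$
$$\chi*\big(A(\nabla\phi):\nabla^2\phi\big)=A(\nabla\psi):(\nabla^2\psi+\nabla^2\chi*F_0)+O(C_LY^2).$$
The gradients of the remainders obey the same bound. Thus (3.2) holds with
$$F=\chi*F_1-b(\nabla\psi)\,\chi*F_0+A(\nabla\psi)\,\chi*\nabla F_0.$$
The factor $1/L$ in (3.3) comes from placing one derivative on $\chi$. Derivatives of the coefficients contribute $O(Y^2)$, which is $O(Y/L)$ for small $\mu$. ∎

## 4. The Hessian of the phase controls the errors

Fix a point $(x,t)$ and a plane wave $W$ with wave vector $p$ and phase $\vartheta(y,s)$. Put
$$e_\xi(y)=e^{i\xi\cdot(y-x)}V(\vartheta(y,t);\xi).$$

**Lemma 4.1.** *Let $\Lambda$ be a bounded linear functional on $C^l(B_R(x))$ with $\Lambda e_\xi=O(|\xi|^j)$. For $T\ge1$, every bounded solution $v$ of the linearization about $W$ satisfies*
$$|\Lambda v(t)|^2\le C_{l,R,j}\|\Lambda\|^2\,T^{-j}\int E_{\sqrt T}\big(y-x+b(p)T\big)|v(y,t-T)|^2dy.$$

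*Proof.* Take $x=0$ and write $b=b(p)$, $v_0=v(t-T)$. Gaussian bounds as in (2.2), with interior estimates, settle bounded $T$. They also allow us to assume that $v_0$ has compact support.

Let $\beta\in T^{-1/2}\{\pm1\}^n$ and $\zeta=\xi+i\beta$. The Bloch decomposition of $e^{\beta\cdot y}v_0$ gives
$$v(y,t)=\int_{\Omega_p}e^{i\zeta\cdot y}\big(e^{T\mathcal L(\zeta)}\check v(\cdot,\xi)\big)(\vartheta(y,t))\,d\xi,\qquad\|\check v\|_{L^2(\mathbb T\times\Omega_p)}\le C\|e^{\beta\cdot y}v_0\|_2.$$
Choose a small $\xi_0>0$. For large $T$, the following bounds hold from $L^2(\mathbb T)$ to $C^l(\mathbb T)$, uniformly in $p\in\mathcal K'$:

- For $|\xi|\le\xi_0$, we have $e^{T\mathcal L(\zeta)}=e^{T\lambda(\zeta)}\Pi(\zeta)+O(e^{-cT})$, where $\Pi(\zeta)$ is the spectral projection onto $V(\cdot;\zeta)$.
- For the other $\xi\in\Omega_p$, we have $e^{T\mathcal L(\zeta)}=O(e^{-cT-c|\xi|^2})$.

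On compact sets of $\xi$ these follow from stability and perturbation theory for analytic semigroups. For large $\xi$ they follow from an energy estimate, since $|\xi+j'p|\ge|\xi|$ for $j'\in\mathbb Z$.

By analyticity, $|\Lambda e_\zeta|\le C\|\Lambda\||\zeta|^j$. Also $\operatorname{Re}\lambda(\zeta)\le b\cdot\beta-c|\xi|^2+C|\beta|^2$. Cauchy–Schwarz in $\xi$ gives
$$|\Lambda v(t)|\le C\|\Lambda\|\big(e^{Tb\cdot\beta}T^{-j/2-n/4}+e^{-cT}\big)\|e^{\beta\cdot y}v_0\|_2\le C\|\Lambda\|T^{-j/2-n/4}\|e^{\beta\cdot(y+bT)}v_0\|_2.$$
Finally, split $v_0$ over the $2^n$ orthants with vertex $-bT$. On each orthant choose the $\beta$ for which the weight decays in every coordinate. ∎

For a function $h$ and a vector $k_0$, define
$$\mathcal A_Th(x,t)=\int E_{\sqrt T}(y-x+b_0T)\,h(y,t-T)\,dy,\qquad\mathcal N(t)=\|\nabla\phi(t)-k_0\|_\infty+\|Z(t)\|_\infty.$$

**Proposition 4.2.** *Let $L$ be large, $T\ge1$, $\mu\le\mu(L,T)$ and $t\ge T+1$. At every point $(x,t)$,*
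$$Z^2\le C\mathcal A_T(Z^2),\qquad Z\le CT^{-1/2}\mathcal N(t-T),\tag{4.1}$$
$$Z^2\le C|\nabla^2\psi|^2+C_LT^{-1}\mathcal A_T(Z^2).\tag{4.2}$$
*Here $C$ is independent of $L$ and $T$, and $C_L$ is independent of $T$.*

*Proof.* Let $p=\mathcal A_T\nabla\phi(x,t)\in\mathcal K'$. Choose the plane wave $W$ with wave vector $p$ and $\mathcal A_T(\phi-\vartheta)(x,t)=0$. Put $S^2=\mathcal A_T(|u-W|^2)(x,t)$. We have
$$|u-W|\le C\big(|\phi-\vartheta|+|\nabla\phi-p|+|w|\big).$$
Applying (2.1) once, respectively twice, gives
$$S^2\le CT\,\mathcal N(t-T)^2,\qquad S^2\le CT^2\mathcal A_T(Z^2)\le CT^2\mu^2.\tag{4.3}$$
For small $\mu$ we have $T|b(p)-b_0|\le1$. So the weight in Lemma 4.1 is comparable to the weight in $\mathcal A_T$.

Let $v$ solve the linearized equation with data $u-W$ at time $t-T$. Let $P$ be a local functional that vanishes on plane waves, and let $dP$ be its derivative at $W$. By (2.3),
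$$P=dP[v(t)]+O(C_{P,T}S^2).$$
By (2.6), $e_0$ and $-i\partial_{\xi_j}e_\xi|_{\xi=0}$ are tangent to the family of plane waves. Hence
$$dP[e_\xi]=\mathcal B_P(\xi\otimes\xi)+O(|\xi|^3)$$
for a linear map $\mathcal B_P$ on symmetric matrices. Lemma 4.1 with $\Lambda=d\mathbf Z$ and $j=2$ gives $Z\le CS/T+C_TS^2$. With (4.3), this proves (4.1).

Now take $P=H:=\nabla^2\psi$. By (2.6) and exactness on plane waves, the derivative of $(\phi-F_0)(y)$ in the direction $e_\xi$ equals $e^{i\xi\cdot(y-x)}(1+O(|\xi|^2))$, uniformly in $y$. Convolving with $\nabla^2\chi$ shows that $\mathcal B_H=-\mathrm{Id}+O(L^{-2})$.

Thus $\mathcal B=\mathcal B_{\mathbf Z}\mathcal B_H^{-1}$ is bounded independently of $L$. The functional $\Lambda=d\mathbf Z-\mathcal B\,dH$ satisfies the hypothesis of Lemma 4.1 with $j=3$. Therefore
$$|\mathbf Z-\mathcal BH|\le C_LT^{-3/2}S+C_{L,T}S^2,$$
and (4.2) follows from (4.3). ∎

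Choose $T_1=T_1(L)$ with $C_L/T_1\le1/4$ in (4.2). Call a positive weight $\rho(x,t)$, integrable in $x$, *slow* if $|\nabla_{x,t}\log\rho|\le\delta$. We fix $\delta=\delta(L)\le1/(2L)$ so small that every slow weight satisfies, for $h\ge0$,
$$\int\rho(t)\,\mathcal A_{T_1}h(t)\le2\int(\rho h)(t-T_1).$$
Averaging $h$ over balls of radius $L$ changes $\int\rho h$ by at most a factor $2$. Write
$$\mathcal Y(s,t)=\int_s^t\!\!\int\rho Y^2.$$

**Corollary 4.3.** *There is $C_1$, independent of $L$, such that for every slow weight and $1\le s\le t$,*
$$\mathcal Y(s,t)\le C_1\int_s^t\!\!\int\rho|\nabla^2\psi|^2+2\mathcal Y\big(s,\min\{t,s+T_1\}\big).\tag{4.4}$$
*For $t\ge3$ and every constant vector $p$,*
$$\rho\,\big(|\nabla\phi-p|^2+Z^2\big)(x,t)\le C_L\Big(\int\rho|\nabla\psi-p|^2(t)+\mathcal Y(t-2,t)\Big).\tag{4.5}$$

*Proof.* Average (4.2) over $B_L(x)$, multiply by $\rho$, and integrate over space and over times in $[s+T_1,t]$. The last term contributes at most $\frac12\mathcal Y(s,t)$. This gives (4.4).

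Next, average the first inequality of (4.1) over $T\in[1,2]$. This bounds $\rho(x,t)\sup_{B_{L+1}(x)}Z(t)^2$ by $C_L\mathcal Y(t-2,t)$. For $|y-x|\le1$ we also have $|\nabla\phi(x)-\nabla\psi(y)|\le C_L\sup_{B_{L+1}(x)}Z$. Together these give (4.5). ∎

We fix $L$ once, larger than finitely many $L$-independent constants that occur in Sections 5, 6 and 8. We keep the notation $C_L$ in the differential inequalities where this matters. Elsewhere, $C$ may depend on $L$.

## 5. A maximum principle, and global stability

Let $g\equiv k_0$ and $b_0=b(k_0)$. Assume $\mathcal N\le\mu$ on $[1,t]$, so that (B) holds. From now on, $A$ and $b$ without arguments are evaluated at $\nabla\psi$. A bar denotes convolution with $E_{R_0}$, where $R_0$ is chosen below.

Given $x_0$ and $R\ge1$, solve backwards in $s\in[1,t]$:
$$-G_s=\nabla\cdot(\bar A\nabla G+\bar bG),\qquad G(t)=E_R(\cdot-x_0),\qquad\rho:=\bar G.\tag{5.1}$$
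Both $G$ and $\rho$ are probability densities.

The quotient $G/G(t)$ solves a uniformly parabolic equation with bounded smooth coefficients and terminal value $1$. On $[1,t]$ it is therefore bounded above and away from zero, and the spatial derivatives of $\log G$ are bounded. We use these bounds only to justify integration by parts.

Moving the derivatives in (5.1) onto $E_{R_0}$ gives $|\nabla_{x,s}\rho|\le C\rho/R_0$. Fix $R_0=R_0(L)$ so that $\rho$ is slow. For smooth $z$ of polynomial growth,
$$\frac d{ds}\int\rho z=\int G\big(\bar z_s+\bar b\cdot\nabla\bar z-\nabla\cdot(\bar A\nabla\bar z)\big).\tag{5.2}$$

**Lemma 5.1.** *For $1\le s\le t$,*
$$\int_s^t\!\!\int\frac{|\nabla^2G|^2}G\le C\big(R^{-2}+\mathcal Y(s,t)\big).$$

*Proof.* Use the reversed time $\tau=t-s$. Put $\ell=\log G$ and $v=\bar A\nabla\ell+\bar b$, and write $\ell_i,\ell_{ij}$ for derivatives of $\ell$. Then $G_\tau=\nabla\cdot(Gv)$ and $\ell_\tau=\nabla\cdot v+v\cdot\nabla\ell$. The Fisher information $I=\int G|\nabla\ell|^2$ satisfies $I(0)\le R^{-2}$ and
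$$\begin{aligned}I'&=-2\int Gv_i\ell_j\ell_{ij}+2\int G\ell_j\,\partial_j(\partial_iv_i+v_i\ell_i)\\&=2\int\ell_j\,\partial_i(G\,\partial_jv_i)=-2\int G\ell_{ij}\,\partial_jv_i.\end{aligned}$$
With $\mathcal D=\int G|\nabla^2\ell|^2$, it follows that
$$I'\le-2a_0\mathcal D+C\int G|\nabla^2\ell|\big(|\nabla\bar A||\nabla\ell|+|\nabla\bar b|\big).$$
Another integration by parts gives
$$\int G|\nabla\ell|^4=-\int G\,\nabla\cdot(|\nabla\ell|^2\nabla\ell)\le C\int G|\nabla\ell|^2|\nabla^2\ell|,$$
and hence $\int G|\nabla\ell|^4\le C\mathcal D$. By the inequalities of Hölder, Young and Jensen,
$$I'+a_0\mathcal D\le C\int G\big(|\nabla\bar A|^4+|\nabla\bar b|^2\big)\le C\int\rho Y^2.$$
Integrate in time and use $\nabla^2G=G(\nabla^2\ell+\nabla\ell\otimes\nabla\ell)$. ∎

**Proposition 5.2 (maximum principle).** *There are $\mu_0,c,C>0$, independent of $R$ and $t$, with the following property. If $\mu\le\mu_0$, $|p-k_0|\le\mu$ and $q=\nabla\psi-p$, then for $1\le s\le t$*
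$$\int\rho|q|^2(t)+c\,\mathcal Y(s,t)\le\int\rho|q|^2(s)+C\mathcal Y\big(s,\min\{t,s+T_1\}\big)+C\frac{\mu^2}{R^2}.\tag{5.3}$$

*Proof.* Put $z=|q|^2$ and note that $|q|\le C\mu$. Differentiating (3.2) gives
$$z_s+b\cdot\nabla z-A:\nabla^2z\le-2a_0|\nabla^2\psi|^2+2q_i\partial_i\partial_jF_j+C_L\mu Y^2.$$
By (3.3),
$$q_i\partial_i\partial_jF_j=\partial_i\partial_j(q_iF_j)+O(Y^2/L).$$
We convolve with $E_{R_0}$. We have $|\nabla z|+|\nabla^2z|\le C\mu Y$ and $|\nabla A|+|\nabla b|\le CY$. So (2.1) and Cauchy–Schwarz bound the commutators:
$$\big|\overline{b\cdot\nabla z}-\bar b\cdot\nabla\bar z\big|+\big|\overline{A:\nabla^2z}-\nabla\cdot(\bar A\nabla\bar z)\big|\le CR_0\,\mu\,\overline{Y^2}.$$
Now (5.2) gives
$$\frac d{ds}\int\rho z\le-2a_0\int\rho|\nabla^2\psi|^2+\Big(\frac CL+C_L\mu\Big)\int\rho Y^2+2\int\partial_i\partial_jG\;\overline{q_iF_j}.$$
Write $\mathcal Y=\mathcal Y(s,t)$. By Lemma 5.1, the time integral of the last term is at most
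$$C\mu\,(R^{-2}+\mathcal Y)^{1/2}\mathcal Y^{1/2}\le\Big(\frac1L+C\mu\Big)\mathcal Y+C_L\frac{\mu^2}{R^2}.$$
By (4.4), the first term supplies $-2a_0\mathcal Y/C_1$, up to the initial layer $[s,s+T_1]$. For $L$ large and $\mu_0$ small, it absorbs all the other multiples of $\mathcal Y$. ∎

**Proof of (1.3).** We choose constants $R,T,\Gamma$ in this order and put $\mu=\Gamma\varepsilon$. Suppose $\mathcal N\le\mu$ on $[1,t]$, where $t\ge T+1$. By (4.1),
$$\|Z(t)\|_\infty\le C\mu T^{-1/2}.$$
Apply (5.3) with $s=1$ and $p=k_0$, and use (2.4) on $[1,1+T_1]$. This gives
$$\int\rho|\nabla\psi-k_0|^2(t)\le C\varepsilon^2+C\mu^2R^{-2}.$$
At time $t$ we have $|\nabla\phi(x_0)-\nabla\psi(y)|\le C\langle y-x_0\rangle\|Z\|_\infty$ and $\int\rho\,\langle y-x_0\rangle\le CR$. Since $x_0$ is arbitrary,
$$\mathcal N(t)\le C\varepsilon+C\mu R^{-1}+C\mu RT^{-1/2},$$
with $C$ independent of $R,T,\Gamma$ and $t$.

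Choose $R$, then $T$, so that the last two terms sum to at most $\mu/4$. Choose $\Gamma\ge4C$ so large that (2.4) gives $\mathcal N\le\mu/2$ on $[1,T+1]$. Finally take $\varepsilon_0$ small enough for all the restrictions on $\mu$.

The bound $\mathcal N\le\mu$ then improves to $\mathcal N\le\mu/2$. By continuity, $\mathcal N\le\Gamma\varepsilon$ for all $t\ge1$. ∎

## 6. Whitham's equation: proof of (1.4)

We use comparison, $L^\infty$ contraction and finite propagation speed for viscosity solutions [CL]. In particular, $|\nabla\Phi-k_0|\le\varepsilon$.

Fix $(x_0,t)$ with $t\ge1$, and put $\nu=\varepsilon/\sqrt t$. Consider the inf-convolution
$$\Phi^\nu(x,s)=\inf_y\Big\{\Phi(x+y,s)-k_0\cdot y+\frac\nu2|y|^2\Big\}.$$
It satisfies the same gradient bounds as $\Phi$. It also has the standard properties
$$|\Phi^\nu-\Phi|\le\frac{\varepsilon^2}{2\nu},\qquad\nabla^2\Phi^\nu\le\nu\,\mathrm{Id}\ \text{ in distributions},\qquad\Phi^\nu_s+\omega(\nabla\Phi^\nu)\ge0\ \text{ a.e.}$$
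Let $h=\psi-\Phi^\nu$, so that $Y+|\nabla_{x,s}h|\le C_L\varepsilon$. We use a weight of Cole–Hopf type:
$$\rho=e^{Mh-\sigma\langle x-x_0\rangle},\qquad M=\frac\gamma\varepsilon,\qquad\sigma=\frac\delta{2t},\qquad\Sigma(s)=\int\rho.$$
Take $\gamma=\gamma(L)$ small, and then $\varepsilon_0$ small. Then $\rho$ is slow, $Y+|\nabla h|\le1/M$, and $M$ exceeds any prescribed $C_L$. Moreover, the matrix
$$\hat A=A+M^{-1}\nabla_k^2\omega(\nabla\psi)+LM\,\nabla^2\psi$$
satisfies $a_0/2\le\hat A\le C$. By (3.3), $|\nabla\hat A|\le CMY$ with $C$ independent of $L$.

From (3.2),
$$h_s\le-b\cdot\nabla h+C|\nabla h|^2+A:\nabla^2\psi+\nabla\cdot F+Q.$$
Since $\nabla\rho=\rho(M\nabla h+O(\sigma))$, integration by parts gives
$$-\int\rho\,b\cdot\nabla h\le\frac1M\int\rho\,\big(\nabla_k^2\omega:\nabla^2\psi+C\sigma\big),\qquad\int\rho\,\nabla\cdot F\le C\int\rho\,(M|\nabla h|+\sigma)Y.$$
The terms linear in $\nabla^2\psi$ add up to $\hat A:\nabla^2\psi-LM|\nabla^2\psi|^2$. Using $\nabla^2\psi\le\nabla^2h+\nu\,\mathrm{Id}$ and integrating by parts,
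$$\int\rho\,\hat A:\nabla^2\psi\le\int\rho\Big(C\nu-\frac{a_0}2M|\nabla h|^2+C(MY+\sigma)|\nabla h|\Big).$$
Young's inequality now yields
$$\Sigma'=M\int\rho h_s\le C(M\nu+\sigma)\Sigma+M^2\int\rho\big(C_2Y^2-L|\nabla^2\psi|^2\big),\tag{6.1}$$
with $C_2$ independent of $L$. We require $L\ge C_1C_2$.

By (4.4), the integral of the last term over any interval $[1,s]$ is at most $CM^2\mathcal Y(1,1+T_1)$. This is at most $C\Sigma(1)$, because $MY\le1$ and $\rho$ is slow. Gronwall's inequality gives
$$\Sigma(t)\le Ce^{CM\nu t}\,\Sigma(1).$$
Slowness gives $\Sigma(t)\ge ce^{Mh(x_0,t)}$. By (2.4), $\Sigma(1)\le Ct^ne^{CM(\varepsilon+\varepsilon^2/\nu)}$. Hence
$$h(x_0,t)\le C\big(\varepsilon+\varepsilon^2/\nu+\nu t+\varepsilon\log t\big)\le C\varepsilon\sqrt t.$$
Since $|\psi-\phi|\le C\varepsilon$ when $\chi_1$ is even, as we may assume, this bounds $\phi-\Phi$ from above. The same argument for $-\psi$ and $-\Phi$, with Hamiltonian $-\omega(-\cdot)$, gives the lower bound. This completes the proof of Theorem 1. ∎

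## 7. Rarefaction waves and shocks

Let $n=1$ and suppose $\omega''$ does not vanish. We first show that a phase which is nearly affine on a large scale is close to that of a plane wave pointwise.

**Lemma 7.1.** *Let $\varepsilon_0$ in Theorem 1 be sufficiently small. For each $\eta>0$, each sufficiently small $\kappa>0$ and each $\tau\ge\tau_0(\eta,\kappa)$, the following holds. Let $u$ be as in Theorem 1 and let $p\in\mathcal K'$. Suppose $\phi(y,s)-py+\omega(p)s$ has oscillation at most $\kappa\tau$ on $\{|y-x_0|\le\tau/\kappa\}\times[1,\tau]$. Then $|\phi_x-p|+Z\le\eta$ at $(x_0,\tau)$.*

*Proof.* The hypothesis forces $|p-k_0|\le C\varepsilon_0+\kappa^2$. So Proposition 5.2 applies with $\mu=\mu_0$. Use the weight (5.1) with terminal time $\tau$ and $R\le\tau$. Taking $s=1$ in (5.3) gives $\mathcal Y(1,\tau)\le C$.

Let $h=\psi-py+\omega(p)s$, minus its value at $(x_0,\tau)$, and let $q=h_y$. Since $q$ is bounded,
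$$|h|\le C\big(1+\kappa\tau+\kappa|y-x_0|^2/\tau\big).$$
By (5.1), the moment $m_2=\int G|y-x_0|^2$ satisfies $|m_2'|\le C(1+\sqrt{m_2})$. So $m_2\le C\tau^2$, and $\int\rho|h|\le C(1+\kappa\tau)$.

By (5.2), (3.2) and (2.1),
$$\frac d{ds}\int\rho h=\int\rho\,\big\{\omega(p)-\omega(\psi_y)-\omega'(\psi_y)(p-\psi_y)\big\}+O\Big(\int\rho Y\Big).$$
The expression in braces has a fixed sign and modulus at least $cq^2$. Therefore
$$\int_1^\tau\!\!\int\rho q^2\le C(\kappa\tau+\sqrt\tau).$$
Average (5.3) over $s\in[1,\tau/2]$. Then apply (4.5), using $\rho(x_0,\tau)\ge c/R$. We get
$$\big(|\phi_x-p|^2+Z^2\big)(x_0,\tau)\le CR(\kappa+\tau^{-1/2})+C/R.$$
Choose $R$ large, then $\kappa$ small and $\tau$ large. ∎

**Proof of Theorem 2.** We may assume $\eta$ is small, and it suffices to prove the first bound with $C\eta$.

*Step 1: the reference solution.* Since $\omega'(g)$ is nondecreasing, the relation $k^g=g(x-t\omega'(k^g))$ defines a global Lipschitz solution of $k_t+\omega(k)_x=0$. It satisfies
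$$|k^g_x|+|k^g_t|\le\frac C{t+1/\varepsilon}.\tag{7.1}$$
The map $k\mapsto k-g(x-t\omega'(k))$ has slope at least $1$. So the solutions with data $g\pm\varepsilon$ differ from $k^g$ by at most $\varepsilon$. The function $\Phi_x$ is the entropy solution with data $\phi_0'$. Comparison of entropy solutions [K] gives $|\Phi_x-k^g|\le\varepsilon$.

*Step 2: localization.* Let $\kappa$ be small and $\tau$ large. Suppose that at time $s$, for some $\varphi$ and $k_0\in\mathcal K$,
$$|u-U(\varphi;k_0)|+|\varphi'-k_0|\le C\eta\quad\text{on }I=\{|x-x_0|\le3\tau/\kappa\}.$$
Extend $\varphi|_I$ continuously with slope $k_0$ to a function $\tilde\varphi$. Let $\tilde u$ be the solution that at time $s$ equals $u$ on $I$ and $U(\tilde\varphi;k_0)$ elsewhere. Theorem 1 applies to $\tilde u$.

By (2.2) and interior estimates, $u-\tilde u$ and its derivatives are $O(e^{C\tau-\tau/(2\kappa)})=O(e^{-\tau})$ on
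$$\{|x-x_0|\le2\tau/\kappa\}\times[s+1,s+\tau+1].$$
So the phase of $u$ is defined there. It agrees with the phase $\tilde\phi$ of $\tilde u$ up to $O(e^{-\tau})$, as do the local functionals.

*Step 3: induction.* Take $\kappa\le\eta$ small enough for Step 2 and for Lemma 7.1 with accuracy $\eta/4$. Then take $\varepsilon$ small depending on $\kappa$. Set
$$t_0=0,\qquad\tau_j=\kappa^4(t_j+1/\varepsilon),\qquad t_{j+1}=t_j+\tau_j.$$
All $\tau_j$ are large, $t_j\to\infty$, and $\sum_{i\le j}\sqrt{\tau_i}\le C\kappa^{-4}\sqrt{\tau_j}$.

Write $\varphi_0=\phi_0$ and $\varphi_j=\phi(t_j)$ for $j\ge1$. We claim that
$$\|\varphi_j'-k^g(t_j)\|_\infty+\|u(t_j)-U(\varphi_j;\varphi_j')\|_\infty\le\eta,\qquad\|\varphi_j-\Phi(t_j)\|_\infty\le\sum_{i<j}\sqrt{\tau_i}.\tag{7.2}$$
This holds for $j=0$. Assume it for $j$, fix $x_0$, and put $p=k^g(x_0,t_j)$ and $\tau=\tau_j$. By (7.1), $|k^g-p|\le C\kappa^3$ on $I\times[t_j,t_{j+1}+1]$. So Step 2 applies with $s=t_j$ and $k_0=p$.

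On the region of Step 2, estimate (1.4), contraction and finite propagation speed give
$$|\tilde\phi-\Phi|\le\sum_{i<j}\sqrt{\tau_i}+C\eta\sqrt{\tau_j}.$$
This proves the second part of (7.2) for $j+1$. It also shows that, on the same region,
$$\operatorname{osc}\big(\tilde\phi-py+\omega(p)s\big)\le C\kappa^{-4}\sqrt\tau+C(\varepsilon+\kappa^3)\tau/\kappa\le\kappa\tau.$$
Lemma 7.1, applied to $\tilde u$, proves the first part of (7.2) for $j+1$.

On $[t_j+1,t_{j+1}+1]$, estimate (1.3) for $\tilde u$ gives $|\phi_x-k^g|+|w|\le C\eta$. The lifts from different steps and centres agree, since at time $t_j+1$ they are all within $C\eta$ of $\varphi_j-\omega(p)$. This proves the global bounds.

*Step 4: asymptotics.* Let $\Phi^{\rm R}$ solve (1.2) with data $k_\pm x$ for $\pm x>0$, so that $\Phi^{\rm R}_x=k^{\rm R}$. The initial difference $\phi_0-\Phi^{\rm R}(0)$ has oscillation $o(t)$ on every interval of length $Ct$. By contraction, finite propagation speed and Step 3, $\phi-\Phi^{\rm R}$ has oscillation $o(t)$ on $\{|x-x_0|\le t\}\times[1,t]$, uniformly in $x_0$.

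Given $\eta'>0$, choose $\kappa'$ for Step 2 and Lemma 7.1. Put $\tau=\alpha t$ with $\alpha\le\kappa'^4$ small, and put $p=k^{\rm R}(x_0/t)$. By Step 3 and (7.1), we can localize at time $t-\tau$ with parameter $\kappa'$ and $k_0=k^g(x_0,t-\tau)$.

For a rarefaction wave, $|k^{\rm R}-p|\le C\alpha/\kappa'$ on the localized region. For a shock with $|x_0-c_st|\ge\gamma t$, we have $k^{\rm R}=p$ there once $\alpha/\kappa'$ is small compared with $\gamma$.

In both cases the hypothesis of Lemma 7.1 holds for large $t$. Hence $|\phi_x-p|+Z\le2\eta'$ at $(x_0,t)$, uniformly in $x_0$. ∎

## 8. Diffusive mixing: proof of Theorem 3

Here $b\equiv c_g$, so (B) does not require $\phi_x$ to be nearly constant. Pass to the frame moving with speed $c_g$ and subtract the constant frequency from the phases. Then $\omega$ drops out of (3.2) and of the equation for $\Psi$. Corollary 4.3 remains valid after decreasing $\delta$.

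The function $k=\Psi_x$ solves $k_t=(A(k)k_x)_x$ and stays in the convex hull of its initial range. Gaussian bounds [A] give $|k-g|\le C\varepsilon(1+\sqrt t)$. Rescaled interior De Giorgi–Nash and Schauder estimates [LSU] then give
$$\sqrt t\,|\Psi_{xx}|+t|\Psi_{xt}|\le C\min\{1,\varepsilon(1+\sqrt t)\}.\tag{8.1}$$

Assume that
$$\mathcal M:=\|\phi_x-\Psi_x\|_\infty+\|Z\|_\infty\le\mu\quad\text{on }[1,t],$$
with $\varepsilon\le\mu$ small. Then (B) holds. The difference $h=\psi-\Psi$ satisfies $|h_x|+|h_s|\le C_L\mu$ and $|h(1)|\le C_L\varepsilon$. It solves
$$h_s=(\tilde Ah_x+F)_x+Q,\qquad\tilde A=\int_0^1A(\Psi_x+\alpha h_x)\,d\alpha\ge a_0.\tag{8.2}$$

*Step 1: the phase error.* Let $\rho=e^{\pm Mh-\sigma\langle x-x_0\rangle}$ with $\sigma=\delta/(2t)$. Now $M\ge1$ is fixed and exceeds the constant $C_L$ in (3.3). For small $\mu$ the weight is slow. By (8.2),
$$\pm\int\rho h_s\le\int\rho\Big(-\frac{a_0}2Mh_x^2+CMY^2+C\sigma\Big).$$
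We have $\psi_{xx}^2\le2\psi_{xx}h_{xx}+\Psi_{xx}^2$ and $|(\rho\psi_{xx})_x|\le C\rho Y/L$. Integration by parts and (8.1) give
$$L\int\rho\psi_{xx}^2\le C\int\rho\,\big(Y|h_x|+L/s\big).$$
Combining the two estimates, $\Sigma=\int\rho$ satisfies
$$\Sigma'\le C_L(s^{-1}+\sigma)\Sigma+M^2\int\rho\,(C_3Y^2-L\psi_{xx}^2),$$
with $C_3$ independent of $L$. We require $L\ge C_1C_3$. As after (6.1), estimate (4.4) and Gronwall's inequality give $\Sigma(t)\le Ct^C\Sigma(1)$, and $\Sigma(1)\le Ct$. Hence
$$\|h(t)\|_\infty\le C\log(1+t).\tag{8.3}$$

*Step 2: the wave-number error.* Let $t$ be large. Put
$$R=t^{1/4},\qquad\rho=E_R(\cdot-x_0),\qquad p=\Psi_x(x_0,t),\qquad q=\psi_x-p.$$
The weight is slow, and $q_s=(Aq_x+F_x+Q)_x$. So
$$\frac d{ds}\int\rho q^2\le\int\rho\Big(-2a_0\psi_{xx}^2+\Big(\frac CL+C_L\mu\Big)Y^2+C_LR^{-2}q^2\Big).$$
By (4.4) and Gronwall's inequality, for $s\in[t-R^2,t-R^2/2]$,
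$$\int\rho q^2(t)+\mathcal Y(s,t)\le C\int\rho q^2(s)+C\mathcal Y(s,s+T_1).\tag{8.4}$$
In particular, $\mathcal Y(t-R^2,t)\le C$.

Testing (8.2) with $\rho h$ gives
$$\frac d{ds}\int\rho h^2+a_0\int\rho h_x^2\le C\int\rho\,\big(R^{-2}h^2+(1+|h|)Y^2\big).$$
With (8.3), this yields $\int_{t-R^2}^t\int\rho h_x^2\le C\log^2t$. On the same interval, (8.1) gives $\int\rho|\Psi_x-p|^2\le CR^2/t$.

Average (8.4) over $s$ and apply (4.5). We obtain
$$\big(|\phi_x-\Psi_x|^2+Z^2\big)(x_0,t)\le CR\Big(\frac{\log^2t}{R^2}+\frac{R^2}t\Big)\le Ct^{-1/4}\log^2t.$$

*Step 3: closing the argument.* We have shown that $\mathcal M(t)\le Ct^{-1/8}\log t$ for $t\ge t_*$. The constants $C$ and $t_*$ do not depend on the small numbers $\mu$ and $\varepsilon$.

Fix a small $\mu\le\eta$, and choose $t_1\ge t_*$ beyond which this bound is below $\mu/2$. By (2.4) and the bound on $k-g$, we have $\mathcal M\le\mu/2$ on $[1,t_1]$ for small $\varepsilon$. By continuity, $\mathcal M\le\mu$ for all time. Both estimates of the theorem follow.

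*Step 4: self-similarity.* Suppose $\phi_0'\to k_\pm$. Take $t_j\to\infty$ and $x_j/\sqrt{t_j}\to\xi_*\in[-\infty,\infty]$, and set
$$\Psi_j(y,s)=t_j^{-1/2}\big(\Psi(x_j+\sqrt{t_j}\,y,\,t_js)-\phi_0(x_j)\big).$$
By (8.1) and interior estimates, a subsequence converges locally uniformly for $s\ge0$ and smoothly for $s>0$. The limit solves the phase diffusion equation and stays within $C\sqrt s$ of its initial value. That initial value has slope $k_\pm$ for $\pm(y+\xi_*)>0$.

Such a solution is unique. Indeed, the difference of two of them is bounded on finite time intervals and solves (8.2) with $F=Q=0$, so the maximum principle applies.

Thus $\Psi_x(x_j,t_j)\to k^{\rm mix}(\xi_*)$, where $k^{\rm mix}(\pm\infty)=k_\pm$. Since the sequences were arbitrary, $\Psi_x-k^{\rm mix}(x/\sqrt t)\to0$ uniformly. By Step 3, the same holds for $\phi_x$. ∎

## References

- [A] D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, *Bull. Amer. Math. Soc.* 73 (1967).
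- [AdR] J. Alexopoulos, B. de Rijk, Nonlinear dynamics of reaction-diffusion wave trains under large and fully nonlocalized modulations, arXiv:2508.08637.
- [AL] M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, *Comm. Pure Appl. Math.* 40 (1987).
- [B] S. G. Bobkov, Isoperimetric and analytic inequalities for log-concave probability measures, *Ann. Probab.* 27 (1999).
- [BK] J. Bricmont, A. Kupiainen, Renormalization group and the Ginzburg–Landau equation, *Comm. Math. Phys.* 150 (1992).
- [CL] M. G. Crandall, P.-L. Lions, Viscosity solutions of Hamilton–Jacobi equations, *Trans. Amer. Math. Soc.* 277 (1983).
- [dR] B. de Rijk, Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations, arXiv:2205.04272.
- [dRvW] B. de Rijk, J. van Winden, Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations, arXiv:2601.05832.
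- [DSSS] A. Doelman, B. Sandstede, A. Scheel, G. Schneider, The dynamics of modulated wave trains, *Mem. Amer. Math. Soc.* 199 (2009), no. 934.
- [E] L. C. Evans, Adjoint and compensated compactness methods for Hamilton–Jacobi PDE, *Arch. Ration. Mech. Anal.* 197 (2010).
- [GM] Th. Gallay, A. Mielke, Diffusive mixing of stable states in the Ginzburg–Landau equation, *Comm. Math. Phys.* 199 (1998).
- [HK] L. N. Howard, N. Kopell, Slowly varying waves and shock structures in reaction-diffusion equations, *Stud. Appl. Math.* 56 (1977).
- [IS] S. Iyer, B. Sandstede, Mixing in reaction-diffusion systems: large phase offsets, arXiv:1610.06527.
- [JNRZ] M. Johnson, P. Noble, L. M. Rodrigues, K. Zumbrun, Nonlocalized modulation of periodic reaction diffusion waves, arXiv:1105.5040 and arXiv:1105.5044.
- [K] S. N. Kruzhkov, First order quasilinear equations in several independent variables, *Mat. Sb.* 81 (1970).
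- [LSU] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
- [S] G. Schneider, Diffusive stability of spatial periodic solutions of the Swift–Hohenberg equation, *Comm. Math. Phys.* 178 (1996).
- [SSSU] B. Sandstede, A. Scheel, G. Schneider, H. Uecker, Diffusive mixing of periodic wave trains in reaction-diffusion systems, *J. Differential Equations* 252 (2012); arXiv:1106.4342.
- [W] M. Winkler, Global large-data solutions in a chemotaxis-(Navier–)Stokes system modeling cellular swimming in fluid drops, *Comm. Partial Differential Equations* 37 (2012).
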